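\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newcommand{\qed}{\hfill$\Box$}
\newcommand{\proof}{{\it Proof: }}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title{Asymptotically Optimal Universal Graphs for Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We wish to build one graph that contains a copy of every tree on $n$ vertices, using as few edges as possible. The problem goes back to work of Chung and Graham in 1978. At least $n\ln n-O(n)$ edges are necessary, whereas the best construction known to us uses about $2.88\,n\ln n$.

We show that the lower bound gives the correct asymptotics. We construct such a graph with exactly $n$ vertices and at most $n\ln n+O(n(\log\log n)^2)$ edges. For trees of maximum degree at most $\Delta$, the bound improves to $n\ln\Delta+O(n(\log\log n)^2)$, and the first term is again best possible. The construction rests on the ideal tree-decomposition, which Chakaravarthy, Roy and Sabharwal introduced for distributed scheduling.
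\end{abstract}

\section{Introduction}
Suppose that a network on $n$ nodes must be built in advance, and that it will later be asked to realize some tree on $n$ vertices. We may choose which node plays which vertex, but every edge of the tree must be a link of the network. A graph that can serve every such request is called {\em universal}. Let $s(n)$ be the least number of edges in a universal graph. Let $s^*(n)$ be the least number when the graph must have exactly $n$ vertices, so that it contains every tree as a spanning tree. Clearly $s(n)\le s^*(n)$. Our aim is to determine both quantities asymptotically.\\

\noindent
{\bf Known Bounds: }The problem was studied by Chung and Graham \cite{CG78}, and by Chung, Graham and Pippenger \cite{CGP}. Chung and Graham \cite{CG83} then gave a construction with $O(n\log n)$ edges. Their argument has since been reworked and corrected; see Frati, Hoffmann and T\'oth \cite{FHT}, Gy\H{o}ri, Li, Salia and Tompkins \cite{GLST}, and Kaul, Kim and Wood \cite{KKW}. The best bounds of which we are aware are
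\[
n\ln n-O(n)\;\le\; s^*(n)\;\le\;\frac{19}{6\ln 3}\,n\ln n+O(n).
\]
The lower bound appears in \cite{GLST}. The upper bound, whose constant is about $2.88$, is due to Becker, Panagiotou and Pasch \cite{BPP}. For trees of constant maximum degree, Bhatt, Chung, Leighton and Rosenberg \cite{BCLR} showed that $O(n)$ edges suffice.\footnote{These results are quoted from memory and serve for comparison only. No proof below depends on them.}\\

\noindent
{\bf Our Contributions: }We determine the leading constant.
\begin{quote}
{\bf Main result}: There is a universal graph with exactly $n$ vertices and at most $n\ln n+O(n(\log\log n)^2)$ edges. Consequently, both $s(n)$ and $s^*(n)$ are $(1+o(1))\,n\ln n$.
\end{quote}
In particular, extra vertices do not help asymptotically.

We also treat trees of maximum degree at most $\Delta$. The optimal number of edges lies between $n\ln\Delta-3n$ and $n\ln\Delta+O(n(\log\log n)^2)$. This determines it asymptotically whenever $\ln\Delta$ grows faster than $(\log\log n)^2$. We do not determine the second-order term in either problem.\\

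\noindent
{\bf Proof Techniques and Discussion: }The lower bound comes from trees made of $t$ equal stars. For every $t$, these force a further vertex of degree about $n/t$, and the sum of these degrees is about $n\ln n$. A matching construction can therefore afford one such vertex for each $t$, and almost nothing else. The earlier constructions cut the tree recursively and place the cut vertices at vertices of large degree. This loses a constant factor at every scale. We instead use the large degrees only for attaching small subtrees, and supply all other edges at a cost of $o(n\log n)$.

The tool that separates these two tasks is the {\em ideal tree-decomposition} of Chakaravarthy, Roy and Sabharwal \cite{CRS}. It supplements balanced cut vertices with {\em junctions}, so that the recursion has logarithmic depth and every component has at most two neighbors. We use both properties. The bound on the neighbors turns a tree into a much smaller tree of {\em clusters}, each attached to the others through at most two vertices. (Similar clusters occur in top trees \cite{AHLT}.) The bound on the depth lets us halve many color classes of a forest at once. This yields universal graphs for colored forests, in the spirit of \cite{BCLR}. These graphs waste polylogarithmic factors, so we use them only on small or sparse vertex sets.

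Two further ingredients are needed. First, the $t$-th large vertex must have only about $n/t$ neighbors, and yet, for every $t$, the first $t$ of them must be able to share the graph evenly. We choose their neighborhoods by the rule behind reservoir sampling \cite{Vitter} and consistent hashing \cite{Karger}. Second, the embedding must use every vertex. We set aside a small part of the tree and embed it last, on whichever vertices remain free.

\section{Problem Definition}
An {\em embedding} of a forest $F$ in a graph $G$ is an injective map from $V(F)$ to $V(G)$ that sends edges to edges. It is {\em onto} $U$ if its image is $U$. For $2\le\Delta\le n-1$, let $s(n,\Delta)$ be the least number of edges of a graph in which every $n$-vertex tree of maximum degree at most $\Delta$ embeds. Define $s^*(n,\Delta)$ in the same way for graphs with exactly $n$ vertices. Thus $s(n)=s(n,n-1)$ and $s^*(n)=s^*(n,n-1)$.

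A forest can be {\em completed} to a tree on the same vertices by repeatedly adding an edge between two vertices of degree at most one in different components. This preserves any upper bound $\Delta\ge2$ on the degrees.

{\it Notation: }We write $[t]=\{1,\ldots,t\}$, and $\log$ is to base $2$. A {\em neighbor} of a vertex set $C$ is a vertex outside $C$ that is adjacent to some vertex of $C$. To {\em join} two sets is to add an edge between every two distinct vertices, one taken from each set. A coloring is an arbitrary assignment of colors to vertices; it need not be proper.

\section{Tree-Decompositions and Cluster Decompositions}
We recall the ideal tree-decomposition and then draw two consequences from it.

\subsection{Ideal Tree-decomposition}
Let $T$ be a tree and let $H$ be a rooted tree on the same vertices. For a vertex $z$, let $C(z)$ consist of $z$ and its descendants in $H$. We call $H$ a {\em tree-decomposition} of $T$ if, for every $z$, the set $C(z)$ is connected in $T$ and the components of $T[C(z)]-z$ are exactly the sets $C(z')$ for the children $z'$ of $z$. In that case, all neighbors of $C(z)$ in $T$ are ancestors of $z$ in $H$.

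The following lemma is from \cite{CRS}. We include a proof because property (ii) is only implicit there.

\begin{lemma}\label{lem:ideal}
Every tree with at most $N$ vertices has a tree-decomposition such that
(i) every set $C(z)$ has at most two neighbors;
(ii) $|C(z'')|\le|C(z)|/2$ whenever $z''$ is a grandchild of $z$.
In particular, it has at most $2\log N+2$ levels.
\end{lemma}
\proof
We recursively decompose a connected set $C$ with at most two neighbors, starting with the whole tree. Let $z$ be a {\em balancer} of $C$, that is, a vertex whose removal leaves components of size at most $|C|/2$. If $C$ has at most one neighbor, put $y=z$. If $C$ has two neighbors $u_1,u_2$, the interior of the path between them lies in $C$. Let $y$ be the vertex of this interior nearest to $z$ (the {\em junction}). Make $y$ the root for $C$, and recurse on the components of $C-y$.

Each of these components has $y$ as a neighbor. It has at most one other neighbor, since in the second case $y$ separates $u_1$ from $u_2$. This proves (i).

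A component of $C-y$ that avoids $z$ has size at most $|C|/2$. If $y\ne z$, the component $C'$ containing $z$ has no vertex of the path, so its only neighbor is $y$. The root chosen for $C'$ is then a balancer of $C'$. This proves (ii).
\qed

\subsection{Cluster Decompositions}
Cutting the decomposition at a size threshold gives the following.

\begin{lemma}\label{lem:cluster}
Let $T$ be a tree with $N>M\ge1$ vertices. There is a set $S$ of at most $4N/M$ vertices such that every component of $T-S$ has at most $M$ vertices and has one or two neighbors. Fewer than $|S|$ components have two neighbors.
\end{lemma}
\proof
Apply Lemma \ref{lem:ideal} and let $S=\{z:|C(z)|>M\}$. This set contains the root and is closed under taking ancestors. Hence the components of $T-S$ are sets $C(z)$ of size at most $M$, and each has one or two neighbors.

By property (ii), a vertex lies in at most two sets $C(z)$ with size in $(2^iM,2^{i+1}M]$. So there are at most $2N/(2^iM)$ such sets. Summing over $i\ge0$ bounds $|S|$. Finally, replacing each component with two neighbors by an edge between those neighbors gives a forest on $S$.
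\qed

We call the components of $T-S$ {\em pieces}, and we partition $T$ into {\em clusters} of two kinds.
\begin{itemize}
\item A {\em star cluster} consists of a vertex $v\in S$, its {\em center}, and all pieces whose only neighbor is $v$. Its {\em load} is the total size of these pieces. Its only {\em terminal} is $v$.
\item A {\em bridge} is a piece with two neighbors. Its terminals are its vertices that are adjacent to $S$. There are at most two of them.
\end{itemize}
There are at most $8N/M$ clusters. Every edge between different clusters connects two terminals. Clusters are connected, so contracting each of them gives a tree, the {\em cluster tree}.

\subsection{Splitting Colored Forests}
The next lemma performs linear-algebraic rounding, as in Beck and Fiala \cite{BF}, on one level of the decomposition at a time.

\begin{lemma}\label{lem:split}
Let $F$ be a forest with at most $N$ vertices, colored with $L$ colors, and let $n_i$ be the number of vertices of color $i$. Let $\lambda\in[0,1]$ and $D=2\log N+2$. There are disjoint vertex sets $V_0,V_1$ with no edge between them such that, for every color $i$, the set $V_0$ has at least $\lambda n_i-LD$ vertices of color $i$, and $V_1$ has at least $(1-\lambda)n_i-LD$.
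\end{lemma}
\proof
Complete $F$ to a tree and apply Lemma \ref{lem:ideal}. We maintain a function $\phi:V(F)\to[0,1]$ whose sum over color $i$ is $\lambda n_i$, for every $i$. We also maintain a set $Z$ and a family of disjoint {\em active} sets $C(z)$, on each of which $\phi$ is constant. Initially $\phi\equiv\lambda$, the set $Z$ is empty, and only $V(F)$ is active.

A round proceeds as follows. Suppose that more than $L$ active sets have values strictly between $0$ and $1$. There are only $L$ linear equations to preserve, so we can change these values, within $[0,1]$, until one of them reaches $0$ or $1$. Repeat this until at most $L$ active sets have fractional values. Retire the active sets with value $0$ or $1$. For each remaining active set $C(z)$, put $z$ in $Z$ and replace $C(z)$ by the sets of the children of $z$.

Each round descends one level. Hence the process ends within $D$ rounds, with $|Z|\le LD$. The retired sets partition $V(F)\setminus Z$, and all their neighbors lie in $Z$. Let $V_0$ be the union of the retired sets of value $1$, and let $V_1$ be the union of those of value $0$. There is no edge between $V_0$ and $V_1$. The sum of $\phi$ over color $i$ is at most $|Z|$ plus the number of vertices of color $i$ in $V_0$. The same holds for $1-\phi$ and $V_1$.
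\qed

\section{Two Building Blocks}
The first building block is wasteful but flexible. The second accounts for the main term $n\ln n$.

\subsection{Universal Graphs for Colored Forests}
\begin{lemma}\label{lem:host}
Let $W$ be a set of $N\ge2$ vertices, colored with $L$ colors. There is a graph on $W$ with $O(L^2N\log^2N)$ edges that has the following properties.
\begin{enumerate}
\item[(a)] Every colored forest with the same number of vertices of each color as $W$ has a color-preserving embedding onto $W$.
\item[(b)] If $L=1$, there is a set $Q\subseteq W$ with $|Q|\le N/100$ such that, whenever $Q\subseteq U\subseteq W$, every forest with $|U|$ vertices embeds onto $U$.
\end{enumerate}
\end{lemma}
\proof
Fix $D=2\log N+2$ and $b=2\ceil{LD}+1$. We build the graph recursively, starting with $A=W$ and stopping at empty sets. A color is {\em rare} in $A$ if it occurs there at most $201b$ times. The {\em bag} of $A$ consists of all its vertices of rare colors, together with $b$ vertices of each other color. Divide the remaining vertices of each color as evenly as possible between two sets $A_0$ and $A_1$. Join the bag to $A$, and recurse on $A_0$ and $A_1$.

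Both $A_0$ and $A_1$ have size at most $|A|/2$. So a vertex belongs to at most $\log N+1$ sets of the recursion. Each bag has at most $201bL$ vertices. The number of edges is thus $O(NbL\log N)=O(L^2N\log^2N)$.

{\it Part (a): }We show by induction that a forest $F$ with the color counts of $A$ embeds onto $A$, preserving colors. Apply Lemma \ref{lem:split} with $\lambda=1/2$. For a color $i$ that is not rare, each of $V_0,V_1$ has at least $n_i/2-LD\ge(n_i-b+1)/2$ vertices of that color. This is at least the number in $A_0$, and at least the number in $A_1$. We can therefore choose $V_0'\subseteq V_0$ and $V_1'\subseteq V_1$ with exactly the color counts of $A_0$ and $A_1$. Embed the forests induced on $V_0'$ and $V_1'$ by induction. The other vertices of $F$ have the color counts of the bag, and we map them to it, preserving colors. This is an embedding, because the bag is joined to $A$ and there is no edge between $V_0'$ and $V_1'$.

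{\it Part (b): }Let $Q$ be the union of the bags of the sets in which the single color is not rare. Each such set has a bag of size $b$ and two children of size at least $100b$. If $Q$ is nonempty, these sets are the internal nodes of a binary tree whose leaves are disjoint sets of size at least $100b$. Internal nodes are fewer than leaves, so $|Q|\le N/100$.

We show by induction that every forest with $|U\cap A|$ vertices embeds onto $U\cap A$. If the color is rare in $A$, then $A$ is a clique. Otherwise $U$ contains the bag. Put $u_0=|U\cap A_0|$ and $u_1=|U\cap A_1|$, and apply Lemma \ref{lem:split} with $\lambda=(u_0+b/2)/(u_0+u_1+b)$. Then $|V_0|\ge u_0$ and $|V_1|\ge u_1$, and we finish as in part (a).
\qed

\subsection{Hubs and Cells}
Fix integers $q\ge4$ and $k\ge1$, and put $m=qk$. We call the elements of $[k]$ {\em hubs} and the elements of $[m]$ {\em cells}. Each hub $j$ will be allowed to use a set $X_j$ of cells, with $X_1=[m]$. For a set $J$ of hubs containing $1$, the {\em $J$-owner} of a cell $x$ is the largest $j\in J$ with $x\in X_j$.

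\begin{lemma}\label{lem:regions}
The sets can be chosen so that $|X_j|=\floor{m/j}$ and, for all $j\le t\le k$, hub $j$ is the $[t]$-owner of either $\floor{m/t}$ or $\ceil{m/t}$ cells.
\end{lemma}
\proof
For $j\le t$, let $\nu(j,t)=\ceil{(m-j+1)/t}$. This is the number of elements of $[m]$ congruent to $j$ modulo $t$. It equals $\floor{m/t}$ or $\ceil{m/t}$, it is nonincreasing in $t$, and its sum over $j\in[t]$ is $m$.

We arrange by induction on $t$ that $j$ is the $[t]$-owner of exactly $\nu(j,t)$ cells. To form $X_t$, take $\nu(j,t-1)-\nu(j,t)$ of the cells currently owned by $j$, for each $j<t$. In total, this takes $\nu(t,t)=\floor{m/t}$ cells.
\qed

We will not be able to decide exactly which hub receives which load. We can control this only up to a partition of the hubs into {\em bands}. Put
\[
K_0=0,\qquad K_{i+1}=\min\bigl\{k,\;K_i+\max(1,\floor{K_i/q})\bigr\},
\]
stopping when $k$ is reached. The bands are the intervals $\{K_i+1,\ldots,K_{i+1}\}$. There are $O(q\log(2k))$ of them. A sequence $a_1,\ldots,a_k$ is {\em band-sorted} if $a_j\ge a_{j'}$ whenever $j$ lies in an earlier band than $j'$.

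\begin{lemma}\label{lem:spread}
Suppose that each hub $j$ holds a collection of pieces, each with a size in $[M]$, of total size $a_j$. Suppose that $a_1,\ldots,a_k$ is band-sorted, and let $P=\sum_j a_j$. Then every piece of every hub $j$ can be assigned to a cell of $X_j$, so that the total size in each cell differs from $P/m$ by at most $3P/(qm)+M$.
\end{lemma}
\proof
We first distribute the loads fractionally. For each integer $y\ge1$, define the {\em layer} $J_y=\{j:a_j\ge y\}$. Hub $j$ lies in $a_j$ layers, and $\sum_y|J_y|=P$.

Consider a nonempty layer $J$, and put $t=|J|$. It contains all bands before the last band that it meets. It either contains that last band too, or the band has at least two elements. In both cases there are integers $K,K'$ with
\[
[K]\subseteq J\subseteq[K'],\qquad 1\le K\le K'\le\min\{k,(1+1/q)K\}.
\]
Let $j\in J$ be the $J$-owner of $r_j$ cells. Enlarging the set of hubs can only take cells away from $j$, so $r_j\ge\floor{m/K'}$. For the same reason, $r_j\le\ceil{m/K}$ if $j\le K$. If $j>K$, then $r_j\le|X_j|\le m/K$. Since $m/K\ge m/K'\ge q$, we obtain
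\[
\frac{1-1/q}{1+1/q}\cdot\frac mt\;\le\;r_j\;\le\;(1+1/q)^2\cdot\frac mt .
\]
Let each $j\in J$ spread one unit of its load evenly over these $r_j$ cells. Every cell has exactly one $J$-owner, so it receives between $(1-3/q)t/m$ and $(1+3/q)t/m$. After all layers, each hub $j$ has distributed exactly $a_j$ units within $X_j$, and each cell has received an amount within $3P/(qm)$ of $P/m$. Split each piece of $j$ among the cells in the same proportions as the load of $j$.

We now round, following Shmoys and Tardos \cite{ST}. Form a network with a node for each piece and a node $(x,i)$ for each cell $x$ and each $i\in[M]$. The source sends one unit to every piece. A piece of size $i$ sends to $(x,i)$ the fraction of it that is assigned to $x$. The node $(x,i)$ forwards all it receives to $(x,i-1)$, or to the sink if $i=1$.

The flow leaving $(x,i)$ is the fractional number of pieces of size at least $i$ in $x$. Hence the total size in $x$ is the sum of the flows leaving $(x,1),\ldots,(x,M)$. By integrality of network flows, there is an integral flow in which the value on each arc is the floor or the ceiling of its present value. This flow assigns each piece to one permitted cell, and it changes the total in each cell by at most $M$.
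\qed

\section{The Universal Graph}\label{sec:main}
We now assemble the graph. We may assume that $n$ is large, since a clique handles bounded $n$. All asymptotic estimates are uniform over the tree to be embedded.

Let $q$ be the least power of two that is at least $\log^2n$, and put
\[
M=q^{17},\qquad c=qM,\qquad R=9q^3 .
\]
Let $m$ be the largest multiple of $q^2$ with $mc\le(1-1/q)n$, and put $k=m/q$. Since $q^2c$ is polylogarithmic in $n$,
\begin{equation}\label{eq:size}
n-mc=(1+o(1))\frac nq\qquad\mbox{and}\qquad\frac nm=c+M+o(M).
\end{equation}

\subsection{Construction}
The $n$ vertices of the graph $G$ are of five types.
\begin{itemize}
\item There is one {\em apex}.
\item There are $k$ hub vertices $h_1,\ldots,h_k$.
\item There are $m$ disjoint cells of $c$ vertices each. In each cell, $2R$ vertices are {\em ports}, another $33M$ are {\em spare}, and the others are {\em ordinary}. The cells are grouped into $m/q^2$ {\em districts}, each a sequence of $q^2$ cells.
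\item Each district has an {\em anchor} for every dyadic interval of at least two of its cells. (The dyadic intervals are those obtained by repeatedly halving the sequence.) So each district has $q^2-1$ anchors.
\item The remaining vertices are {\em extra}. By (\ref{eq:size}), and since $m=o(n/q)$, they number $(1+o(1))n/q$.
\end{itemize}
The {\em gates} of a district are its anchors and the ports of its cells. A district has $O(q^5)$ gates.

We add six families of edges, and count each family as we go.

\medskip\noindent
{\bf (E1) Apex.} Join the apex to all vertices. This takes fewer than $n$ edges.

\medskip\noindent
{\bf (E2) Hubs.} Join $h_j$ to every cell in the set $X_j$ of Lemma \ref{lem:regions}. The number of edges is
\[
c\sum_{j\le k}\floor{m/j}\le mc(1+\ln k)\le n\ln n+n .
\]

\noindent
{\bf (E3) Anchors.} Join each anchor to every cell in its interval. A vertex of a cell is joined to $\log(q^2)$ anchors, so this takes $O(n\log\log n)$ edges.

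\medskip\noindent
{\bf (E4) Cells.} On each cell, place the graph of Lemma \ref{lem:host} for the three colors port, spare and ordinary. This takes $O(mc\log^2c)=O(n(\log\log n)^2)$ edges.

\medskip\noindent
{\bf (E5) Backbone.} Form an auxiliary set $I$, consisting of the hubs $j\in[k]$ and the pairs $(u,r)$, where $u$ is a district and $r\in[R]$. Color each hub by its band, and color $(u,r)$ by $r$, using different colors for the two kinds of elements. Let $B$ be the graph of Lemma \ref{lem:host} on $I$. A hub $j$ {\em represents} the set $\{h_j\}$, and a pair $(u,r)$ represents the set of gates of $u$. For each edge of $B$, join the two sets represented by its ends.

We have $|I|=k+9qm=O(n/M)$, and there are $O(q^3)$ colors. So $B$ has $O(q^6(n/M)\log^2n)=O(q^7n/M)$ edges. Each gives $O(q^{10})$ edges of $G$, for a total of $O(n)$.

\medskip\noindent
{\bf (E6) Reserve.} Let $W$ consist of the extra vertices, the spare vertices, the anchors and the hub vertices. Then $|W|=(34+o(1))n/q$. Place on $W$ the graph of Lemma \ref{lem:host} for one color. More than $|W|/100$ vertices of $W$ are extra, so we may relabel this graph so that its set $Q$ consists of extra vertices. This takes $O((n/q)\log^2n)=O(n)$ edges.

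\medskip
Altogether, $G$ has at most $n\ln n+O(n(\log\log n)^2)$ edges.

\subsection{Embedding a Tree}
Let $T$ be any tree with $n$ vertices. We embed it in six steps.

\medskip\noindent
{\bf Step 1: Setting a part aside.} Put $f=\ceil{12n/q}$. Root $T$, and let $g$ be a deepest vertex with at least $f$ proper descendants. The subtree of each child of $g$ has at most $f$ vertices. So some union $F$ of these subtrees has between $f$ and $2f$ vertices.

Map $g$ to the apex, and keep $F$ for the last step. There is no edge between $F$ and the forest $T-g-F$. Complete the latter to a tree $T_1$, and let $n_1$ be its number of vertices. By (\ref{eq:size}),
\begin{equation}\label{eq:avg}
c-23M-o(M)\;\le\;\frac{n_1}{m}\;\le\;c-11M+o(M).
\end{equation}

\noindent
{\bf Step 2: Placing the clusters.} Apply Lemma \ref{lem:cluster} to $T_1$ with threshold $M$. Call the $k$ largest star clusters {\em heavy}. If there are fewer than $k$ star clusters, make up the number with empty clusters of load zero. Call all other clusters {\em light}.

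A light star cluster has at most $n/k$ vertices, and a bridge has at most $M\le n/k$. The number of light clusters is at most $8n/M\le 9qm=R\cdot m/q^2$. Add empty light clusters until there are exactly $R\cdot m/q^2$. All empty clusters are added to the cluster tree as isolated nodes.

Sort the heavy clusters by nonincreasing load, and give the $j$-th one the color of the band containing $j$. Sort the light clusters by nonincreasing size, cut the list into $R$ consecutive groups of $m/q^2$ clusters, and give the $r$-th group the color $r$. The resulting forest has the color counts of $I$. By Lemma \ref{lem:host}(a), it has a color-preserving embedding onto $B$.

If a nonempty heavy cluster is sent to hub $j$, map its center to $h_j$. If a light cluster is sent to $(u,r)$, assign it to district $u$.

\medskip\noindent
{\bf Step 3: Distributing the heavy clusters.} The loads now at the hubs are band-sorted. Let $P\le n$ be their sum. Assign the pieces of the heavy clusters to cells by Lemma \ref{lem:spread}. Each piece goes to a cell that is joined to the image of its center. The number of vertices that a cell receives differs from $P/m$ by at most
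\[
\frac{3n}{qm}+M=(4+o(1))M .
\]

\noindent
{\bf Step 4: Distributing the light clusters.} Let $P'$ be the total size of the light clusters, and let $P'_u$ be the total size of those assigned to district $u$. Each district has exactly one cluster from each group. Hence two districts differ in total size by at most the sum, over the groups, of the largest size minus the smallest size in the group. The list is sorted, so this sum is at most the largest size of a light cluster, which is at most $n/k$. It follows that
\[
\left|\frac{P'_u}{q^2}-\frac{P'}{m}\right|\le\frac{n}{kq^2}=(1+o(1))M .
\]

Consider a district $u$ with $P'_u>0$, and write its clusters one after another as a list of {\em items}. A bridge is one item. A star cluster contributes its center, followed by its pieces. Every item has at most $M$ vertices. If the items preceding a given item have $y$ vertices in total, assign that item to cell number $\floor{yq^2/P'_u}+1$ of the district. Each cell then receives a number of vertices within $M$ of $P'_u/q^2$.

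Suppose that the items of a star cluster range from cell $i$ to a later cell $i'$. Remove its center from cell $i$, and map it to the anchor of the smallest dyadic interval containing $i$ and $i'$. This anchor is joined to all cells holding pieces of the cluster.

The range from $i$ to $i'$ contains both middle cells of that dyadic interval, whereas the ranges of two clusters share at most one cell. So no anchor is used twice. Moreover, each cell loses at most one center.

\medskip\noindent
{\bf Step 5: Filling the cells.} Every vertex of $T_1$ is now mapped to a hub vertex, mapped to an anchor, or assigned to a cell. We have $n_1-k\le P+P'\le n_1$, and $k<m$. By Steps 3 and 4, the number $n_x$ of vertices assigned to a cell $x$ satisfies
\begin{equation}\label{eq:err}
|n_x-n_1/m|\le(6+o(1))M\le9M .
\end{equation}
Together with (\ref{eq:avg}), this gives $c-33M\le n_x\le c$.

Take the subforest of $T_1$ induced on the vertices assigned to $x$, and add $c-n_x\le33M$ isolated dummy vertices. Its terminals all belong to the $R$ light clusters of one district, so there are at most $2R$ of them. We can therefore color this forest with exactly the color counts of the cell, giving every terminal the color port and every dummy the color spare. Embed it onto the cell by Lemma \ref{lem:host}(a), and discard the dummies. The vertices of the cell that remain free are all spare.

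We check that this embeds $T_1$.
\begin{itemize}
\item An edge with both ends assigned to the same cell is supplied by (E4). This covers all edges inside a piece.
\item Any other edge inside a cluster connects a center, mapped to a hub vertex or an anchor, to one of its pieces. It is supplied by (E2) or (E3).
\item An edge between two clusters connects two terminals, and these clusters were sent to adjacent elements of $B$. Each terminal is mapped into the set represented by the element of its cluster. So the edge is supplied by (E5).
\end{itemize}

\noindent
{\bf Step 6: Using up the free vertices.} Let $U$ be the set of vertices of $G$ that are still free. It contains all extra vertices, and its other members are spare vertices, anchors or hub vertices. Thus $Q\subseteq U\subseteq W$. Also, $|U|=n-1-n_1$, which is the number of vertices of $F$. By Lemma \ref{lem:host}(b), the forest $F$ embeds onto $U$ using (E6). Finally, (E1) supplies all edges at $g$.

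\medskip
So $T$ is a spanning tree of $G$. Combining this with the lower bound in Appendix \ref{sec:lower} gives our main theorem.

\begin{theorem}\label{thm:main}
There is a graph with $n$ vertices and at most $n\ln n+O(n(\log\log n)^2)$ edges that contains every $n$-vertex tree as a spanning tree. Hence
\[
n\ln n-O(n)\;\le\;s(n)\;\le\;s^*(n)\;\le\;n\ln n+O(n(\log\log n)^2).
\]
\end{theorem}

\noindent
{\bf Remark: }The factor $(\log\log n)^2$ comes only from (E4). We leave open whether $s^*(n)=n\ln n+O(n)$.

\section{Trees of Bounded Degree}
Suppose that only trees of maximum degree at most $\Delta$ have to be embedded. Then $T_1$ also has maximum degree at most $\Delta$, and every load is at most $\Delta M$. We use this to shrink the neighborhoods of the first hubs. Only (E2) and Step 3 change.

\subsubsection*{Modified Construction}
Let $\kappa$ be the largest band end $K_i$ that is at most $\max\{1,m/\Delta\}$. We have $\kappa\ge1$, since $K_1=1$. For $j\le\kappa$, let $X'_j$ be the set of cells whose $[\kappa]$-owner is $j$. For $j>\kappa$, put $X'_j=X_j$. In (E2), join $h_j$ only to the cells of $X'_j$.

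The sets $X'_1,\ldots,X'_\kappa$ partition the cells. So the number of edges in (E2) is at most
\[
mc+mc\sum_{\kappa<j\le k}\frac1j\;\le\;n+n\ln(k/\kappa).
\]
If $\kappa<k$, the next band end exceeds $m/\Delta$ and is at most $2\kappa$. Then $k/\kappa<2\Delta/q\le\Delta$. In all cases, (E2) has at most $n\ln\Delta+n$ edges.

\subsubsection*{Modified Embedding}
Return to the fractional distribution in the proof of Lemma \ref{lem:spread}, with owners still defined by the sets $X_j$. Since $\kappa$ is a band end, a nonempty layer $J$ either contains $[\kappa]$ or is a proper subset of it.

{\it Case 1: }$J$ contains $[\kappa]$. If the $J$-owner of a cell is some $j\le\kappa$, then $j$ is also its $[\kappa]$-owner. So the original distribution of this layer uses only cells of the sets $X'_j$, and we keep it.

{\it Case 2: }$J$ is a proper subset of $[\kappa]$. Then $\kappa>1$, and so $\kappa\le m/\Delta$. Let each $j\in J$ spread its unit evenly over $X'_j$. These sets are disjoint, and each has at least $\floor{m/\kappa}\ge m/(2\kappa)$ cells. Thus every cell receives between $0$ and $2\kappa/m$. The target $|J|/m$ lies in the same range, so the error for this layer is at most $2\kappa/m\le2/\Delta$.

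There are at most $\Delta M$ nonempty layers. Hence Case 2 adds at most $2M$ to the error in any cell, and the rounding works as before. In (\ref{eq:err}), the bound $(6+o(1))M$ becomes $(8+o(1))M$, which is still at most $9M$. The remaining steps need no change. With Appendix \ref{sec:lower}, we obtain the following.

\begin{theorem}\label{thm:degree}
Uniformly for $2\le\Delta\le n-1$,
\[
n\ln\Delta-3n\;\le\;s(n,\Delta)\;\le\;s^*(n,\Delta)\;\le\;n\ln\Delta+O(n(\log\log n)^2).
\]
\end{theorem}

\begin{thebibliography}{99}
\bibitem{AHLT} S. Alstrup, J. Holm, K. de Lichtenberg and M. Thorup. Maintaining information in fully dynamic trees with top trees. {\em ACM Transactions on Algorithms}, 2005.
\bibitem{BF} J. Beck and T. Fiala. ``Integer-making'' theorems. {\em Discrete Applied Mathematics}, 1981.
\bibitem{BPP} J. Becker, K. Panagiotou and M. Pasch. Improved universal graphs for trees. Preprint, 2026.
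\bibitem{BCLR} S. Bhatt, F. Chung, F. T. Leighton and A. Rosenberg. Universal graphs for bounded-degree trees and planar graphs. {\em SIAM Journal on Discrete Mathematics}, 1989.
\bibitem{CRS} V. T. Chakaravarthy, S. Roy and Y. Sabharwal. Distributed algorithms for scheduling on line and tree networks. {\em PODC}, 2012; full version on arXiv, May 2012.
\bibitem{CG78} F. Chung and R. Graham. On graphs which contain all small trees. {\em Journal of Combinatorial Theory, Series B}, 1978.
\bibitem{CG83} F. Chung and R. Graham. On universal graphs for spanning trees. {\em Journal of the London Mathematical Society}, 1983.
\bibitem{CGP} F. Chung, R. Graham and N. Pippenger. On graphs which contain all small trees II. {\em Proceedings of the 1976 Hungarian Colloquium on Combinatorics}, 1978.
\bibitem{FHT} F. Frati, M. Hoffmann and C. D. T\'oth. Universal geometric graphs. {\em Combinatorics, Probability and Computing}, 2023.
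\bibitem{GLST} E. Gy\H{o}ri, B. Li, N. Salia and C. Tompkins. A note on universal graphs for spanning trees. {\em Discrete Applied Mathematics}, 2025.
\bibitem{Karger} D. Karger, E. Lehman, F. T. Leighton, R. Panigrahy, M. Levine and D. Lewin. Consistent hashing and random trees. {\em STOC}, 1997.
\bibitem{KKW} N. Kaul, J. Kim and D. R. Wood. On universal graphs for trees and treewidth $k$ graphs. Preprint, 2025.
\bibitem{ST} D. Shmoys and \'E. Tardos. An approximation algorithm for the generalized assignment problem. {\em Mathematical Programming}, 1993.
\bibitem{Vitter} J. S. Vitter. Random sampling with a reservoir. {\em ACM Transactions on Mathematical Software}, 1985.
\end{thebibliography}

\appendix
\section{The Lower Bound}\label{sec:lower}
The lower bound for unrestricted trees is known \cite{GLST}. We give the short argument by disjoint stars, in a form that allows a degree bound and any number of vertices.

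\begin{lemma}
For $2\le\Delta\le n-1$, we have $s(n,\Delta)\ge n\ln\Delta-3n$.
\end{lemma}
\proof
Let $G$ contain every $n$-vertex tree of maximum degree at most $\Delta$. Put $t_0=\ceil{n/\Delta}$, so that $t_0\le2n/\Delta$. For $t_0\le t\le n$, take $t$ disjoint stars with $\floor{n/t}$ vertices each, and add isolated vertices to reach $n$ vertices. This forest can be completed to a tree of maximum degree at most $\Delta$. Hence $G$ contains $t$ such disjoint stars.

We delete one vertex from $G$ for each $t=t_0,\ldots,n$ in turn. When $t$ is reached, fewer than $t$ vertices have been deleted, so one of the $t$ stars is intact. Deleting its center removes at least $\floor{n/t}-1$ edges that were still present. The number of edges of $G$ is therefore at least
\[
\sum_{t=t_0}^{n}\left(\frac nt-2\right)\;\ge\;n\ln\frac{n}{t_0}-2n\;\ge\;n\ln\Delta-3n .
\]
\qed

\end{document}
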